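\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,theorem}
\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\upshape}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}}
\numberwithin{equation}{section}

\newcommand{\Proof}[1][]{\noindent{\itshape Proof#1: }}
\newcommand{\EndProof}{~$\Diamond$\bigskip}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\def\N{{\mathbb N}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}}
\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\GG{{\mathbb G}}
\def\cB{\mathcal{B}} \def\cF{\mathcal{F}} \def\cM{\mathcal{M}}
\def\cP{\mathcal{P}} \def\cR{\mathcal{R}} \def\cV{\mathcal{V}}
\def\cX{\mathcal{X}} \def\bN{\mathbf{N}}
\def\Tr{{\rm Tr\,}} \def\rk{{\rm rk\,}} \def\im{{\rm Im\,}}
\def\sm{\setminus} \def\sub{\subset} \def\ol{\overline}
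\def\a{\alpha} \def\b{\beta} \def\g{\gamma} \def\G{\Gamma}
\def\D{\Delta} \def\L{\Lambda} \def\m{\mu} \def\s{\sigma}
\def\x{\xi} \def\ph{\varphi} \def\eps{\varepsilon}

\begin{document}
\title{Disjoint Occurrence and the BK Inequality\\ for Determinantal Point Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every determinantal point process with a Hermitian kernel, discrete or continuous, is shown to satisfy the van den Berg--Kesten inequality: the probability that increasing events occur disjointly is at most the product of their probabilities. This answers a question of Lyons and proves the conjecture of Benjamini, Lyons, Peres and Schramm for uniform spanning trees. Reimer's inequality is a special case. The proof expresses the probability of an increasing event as the normalized dimension of a space of theta functions.
\end{abstract}
{\bf Running head}. {The BK inequality for determinantal processes}

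\section{Introduction}

This paper is concerned with the strength of the repulsion in determinantal point processes (DPP's), that is, in point processes whose correlation functions are the principal minors of a Hermitian kernel. The class contains the fermion processes of Macchi \cite{Ma}, the sine and Ginibre processes of random matrix theory and, on discrete state spaces, the uniform spanning trees and forests \cite{BP, BLPS}.

The repulsion has been expressed by a number of correlation inequalities. Feder and Mihail \cite{FM} and Lyons \cite{L1} proved that spanning trees and discrete DPP's, respectively, are negatively associated: increasing events that depend on disjoint regions are negatively correlated. In the continuum, Georgii and Yoo \cite{GY} asked for a description of the repulsive nature of DPP's. For kernels of norm less than one, they showed that the Papangelou intensity is decreasing and bounded. From this they deduced negative correlations of vacuum events, domination by a Poisson process, and the absence of percolation for small kernels. Negative association was later extended to the continuum \cite{Gh, L2} and to all strongly Rayleigh measures \cite{BBL}.

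Negative association requires the two regions to be fixed in advance. In percolation, and in many other problems, one only knows that two increasing events $A$ and $B$ are realized by disjoint sets of particles, whose location is random. This event is denoted by $A\circ B$. For a product measure $\m$, the inequality of van den Berg and Kesten \cite{BK} states that
\begin{equation}\label{eq:BK}
\m(A\circ B)\le \m(A)\,\m(B)\,.
\end{equation}
Reimer \cite{R} extended it to arbitrary events, and it is also valid for Poisson processes \cite{MR}. It is strictly stronger than negative association \cite{Mk}, and few dependent measures are known to satisfy it. The main examples are the $k$-out-of-$n$ measures \cite{BJ} and the antiferromagnetic Curie--Weiss model \cite{BG}, both treated by reduction to Reimer's work. Benjamini, Lyons, Peres and Schramm \cite{BLPS} conjectured \eqref{eq:BK} for uniform spanning trees, and Lyons \cite[Section 9]{L1} asked whether it holds for all discrete DPP's. To our knowledge both problems have remained open; Goldman \cite{Go2} settled the case of events generated by single points. Two questions thus present themselves:
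\begin{itemize}
\item[--]Does every DPP satisfy the BK inequality?
\item[--]Which structure of a DPP can take over the role of independence?
\end{itemize}
The answer to the first question is affirmative (Theorem~\ref{thm:BK}). No condition is needed beyond the existence of the process, and the events may be realized by infinitely many particles. We obtain in particular the conjecture on spanning trees (Corollary~\ref{cor:trees}), a functional inequality with Poisson bounds for disjoint occurrences (Corollary~\ref{cor:functional}), and exponential decay of connectivities in the Boolean model whenever the mean cluster size is finite (Corollary~\ref{cor:perc}).

The second question is answered by Theorem~\ref{thm:theta}. For a dense set of finite projection kernels, we realize the DPP by choosing a random vertex of an arrangement of hypersurfaces in a complex torus. An increasing event then corresponds to a subspace of a space of theta functions, and its probability is the normalized dimension of this subspace. Disjoint occurrence forces two such subspaces to have a large intersection, even after one of them has been moved by a generic translation of the torus. On the other hand, a finite group of translations acts irreducibly on the theta functions, and this makes the intersection small on average.

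Several ingredients have predecessors. The idea of bounding disjoint occurrences by exhibiting linearly independent vectors is due to Reimer \cite{R}. Interpolation at the vertices of an arrangement goes back, for polynomials, to Chung and Yao \cite{CY}, and theta functions attached to elliptic arrangements were studied by Levin and Varchenko \cite{LV}. The dimension formula and the irreducibility just mentioned are classical \cite[Chapters 3 and 6]{BL}. We include proofs of both, so that no knowledge of abelian varieties is required.

Section~\ref{sec:prelim} introduces DPP's, disjoint occurrence and theta functions. Section~\ref{sec:results} contains the results, and Section~\ref{sec:proofs} their proofs. Three auxiliary facts from complex analysis and measure theory are deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}
\subsection{Determinantal point processes}

Let $E$ be a locally compact separable metric space, $\cB_0$ the family of its relatively compact Borel sets, and $\lambda$ a Radon measure on $E$. Atoms are allowed. We speak of the \emph{discrete case} when $E$ is countable and discrete and $\lambda$ is counting measure.

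A \emph{configuration} is a locally finite subset of $E$, and $\cX$ denotes the set of all configurations. By identifying $\x\in\cX$ with $\sum_{x\in\x}\delta_x$, we regard $\cX$ as a Borel subset of the Polish space $\cM$ of Radon measures on $E$ with the vague topology. The Borel $\s$-algebra $\cF$ of $\cX$ is generated by the counting variables $N_\L(\x)=|\x\cap\L|$, $\L\in\cB_0$. For an operator $K$ on $L^2(E,\lambda)$ we write $K_\L$ for its compression to $L^2(\L,\lambda)$. The operator is \emph{locally trace class} if $K_\L$ is trace class for every $\L\in\cB_0$.

\begin{define}
A probability measure $\m$ on $(\cX,\cF)$ is the \emph{determinantal point process} with locally trace class kernel $K$ if
\begin{equation}\label{eq:DPP}
\int \prod_{x\in\x}\big(1+g(x)\big)\,\m(d\x)=\det(I+gK_\L)
\end{equation}
for all $\L\in\cB_0$ and all bounded measurable $g$ vanishing off $\L$. The right-hand side is a Fredholm determinant.
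\end{define}

For Hermitian $K$, such a process exists if and only if $0\le K\le I$, and it is then unique \cite{Ma, So, ST}; see also \cite{L2}. Its correlation functions are the principal minors of a suitable version of the integral kernel. In the discrete case this means that
\[
\m(\x:\a\sub\x)=\det\big(K(x,y)\big)_{x,y\in\a}\qquad\text{for all finite }\a\sub E\,.
\]

The basic example lives on $[n]=\{1,\ldots,n\}$. Let $M$ be a complex $n\times r$ matrix of rank $r\ge1$, and for $\b\sub[n]$ let $M_\b$ consist of the rows with index in $\b$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:muM}
\m_M(\{\b\})=|\det M_\b|^2/\det(M^*M)\,,\qquad |\b|=r\,,
\end{equation}
defines a probability measure on the subsets of $[n]$. It is the DPP whose kernel is the orthogonal projection $M(M^*M)^{-1}M^*$; see \cite{L1} or \cite[Section 2.2]{L2}.

\subsection{Disjoint occurrence}

A set $A\sub\cX$ is \emph{increasing} if $\x\in A$ and $\x\sub\eta\in\cX$ imply $\eta\in A$. By an \emph{increasing event} we mean an increasing set that is analytic. This includes all increasing sets in $\cF$. Analytic sets are measurable for the completion of every finite Borel measure \cite[Theorem 21.10]{Ke}, and we do not distinguish between a measure and its completion.

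\begin{define}
The \emph{disjoint occurrence} of two increasing events $A$ and $B$ is
\[
A\circ B=\{\a\cup\b:\ \a\in A,\ \b\in B,\ \a\cap\b=\emptyset\}\,.
\]
\end{define}

The configurations $\a$ and $\b$ may be infinite. The set $A\circ B$ is increasing, and it is the image of the analytic set
\begin{equation}\label{eq:G}
G=\{(\a,\b)\in A\times B:\ \a+\b\in\cX\}
\end{equation}
under addition, which is a continuous map from $\cM^2$ to $\cM$. Hence $A\circ B$ is again an increasing event. The operation $\circ$ is associative.

\subsection{Theta functions}\label{subsec:theta}

Let $\GG=\Z+i\Z$ be the ring of Gaussian integers. The Weierstrass function $\s$ of the lattice $\GG$ is entire, has simple zeros at the points of $\GG$ and no other zeros, and satisfies
\begin{equation}\label{eq:sigma}
\s(u+\omega)=\eps(\omega)\exp\big(\pi\ol\omega u+\tfrac\pi2|\omega|^2\big)\,\s(u)\,,\qquad u\in\C,\ \omega\in\GG\,.
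\end{equation}
Here $\eps(\omega)=1$ if $\omega\in2\GG$ and $\eps(\omega)=-1$ otherwise; see Lemma~\ref{lem:sigma}.

Let $1\le r\le n$. We call an $n\times r$ matrix $M$ \emph{admissible} if its entries belong to $\GG$ and any $r$ of its rows are linearly independent. For such a matrix we define linear forms $a_j(z)=(Mz)_j$ on $\C^r$ and put
\[
h(z,w)=\sum_{j=1}^n a_j(z)\,\ol{a_j(w)}=w^*M^*Mz\,,\qquad D=\det(M^*M)\,.
\]
We also need the lattices $\G=\GG^r$ and $\G^*=(M^*M)^{-1}\G\supset\G$. Since the real determinant of a complex linear map is the squared modulus of its complex determinant, the group $\G^*/\G$ has $D^2$ elements. We fix a set $\cR\sub\G^*$ of representatives, with $0\in\cR$.

\begin{define}
A \emph{theta function} for $M$ is an entire function $f$ on $\C^r$ such that $f(z+\g)=e_\g(z)f(z)$ for all $z\in\C^r$ and $\g\in\G$, where
\begin{equation}\label{eq:factor}
e_\g(z)=\chi(\g)\exp\big(\pi h(z,\g)+\tfrac\pi2h(\g,\g)\big)\,,\qquad
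\chi(\g)=\prod_{j=1}^n\eps\big(a_j(\g)\big)\,.
\end{equation}
The vector space of these functions is denoted by $W$. The \emph{rank} of a set $Y\sub\C^r$ is
\[
\rk Y=\dim\{f|_Y:f\in W\}\,.
\]
\end{define}

By \eqref{eq:sigma}, the function $\prod_j\s(a_j(z))$ belongs to $W$. In particular, $W\ne\{0\}$. The zero set of any theta function is $\G$-periodic.

Next we associate configurations to the points of $\C^r$. For a parameter $t\in\C^n$ let
\[
\x_t(z)=\{j\in[n]:\ a_j(z)\in t_j+\GG\}\,,\qquad z\in\C^r .
\]
Thus each $j\in[n]$ labels a periodic family of parallel hyperplanes, and $\x_t(z)$ lists the families passing through $z$. The map $\x_t$ is $\G$-periodic. We also introduce the character
\[
\psi_t(\g)=\exp\Big(2\pi i\;\im\sum_{j=1}^n\ol{t_j}\,a_j(\g)\Big)\,,\qquad \g\in\G\,.
\]

\begin{define}
The parameter $t$ is \emph{regular} if
\begin{itemize}
\item[(R1)] $|\x_t(z)|\le r$ for all $z\in\C^r$, and
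\item[(R2)] $\psi_t(\g)\ne1$ for all $\g\in\G\sm\{0\}$.
\end{itemize}
In this case, a point $z$ with $|\x_t(z)|=r$ is called a \emph{vertex}, and $\cV_t$ denotes a set of representatives of the vertices modulo $\G$.
\end{define}

\begin{rem}\label{rem:regular}
(a) Lebesgue-almost all $t$ are regular. Indeed, if (R1) fails then, for some $\a\sub[n]$ with $|\a|=r+1$, the vector $t_\a=(t_j)_{j\in\a}$ lies in the nullset $M_\a\C^r+\GG^{r+1}$. As for (R2), the imaginary part in the definition of $\psi_t(\g)$ is a non-zero real linear function of $t$ whenever $\g\ne0$.

\smallskip
(b) For $w\in\C^r$ we have
\[
\x_{t+Mw}(z)=\x_t(z-w)\quad\text{and}\quad
\psi_{t+Mw}(\g)=\psi_t(\g)\,e^{2\pi i\,\im h(\g,w)}\,.
\]
So, if $t$ is regular then $t+Mw$ is regular for almost all $w$.

\smallskip
(c) Let $t$ be regular and $|\b|=r$. By (R1), the equation $\x_t(z)=\b$ is equivalent to $M_\b z\in t_\b+\G$. The number of its solutions modulo $\G$ is the index of $M_\b\G$ in $\G$, which is $|\det M_\b|^2$. Therefore $|\cV_t|=D$, and
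\begin{equation}\label{eq:count}
\big|\{v\in\cV_t:\ \x_t(v)\in A\}\big|=D\,\m_M(A)
\end{equation}
for every family $A$ of subsets of $[n]$. In other words, $\m_M$ is the law of the configuration at a uniformly chosen vertex.
\end{rem}

\section{Results}\label{sec:results}

Throughout this section we assume the following.

\medskip\noindent
{\bf Hypothesis (H).} The operator $K$ on $L^2(E,\lambda)$ is Hermitian and locally trace class, $0\le K\le I$, and $\m$ is the DPP with kernel $K$.

\medskip
For Hermitian kernels this is just the condition for existence. In particular, $1$ may belong to the spectrum of $K$, and all locally trace class projections are included. Our main result is the BK inequality.

\begin{thm}\label{thm:BK}
For any increasing events $A_1,\ldots,A_m$,
\[
\m(A_1\circ\cdots\circ A_m)\le\m(A_1)\cdots\m(A_m)\,.
\]
\end{thm}

Before drawing consequences we compare the theorem with the known inequalities.

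\begin{rem}\label{rem:scope}
(a) If $A$ depends only on $\x\cap\L$ and $B$ only on $\x\sm\L$, then $A\circ B=A\cap B$. So the theorem contains the negative association of DPP's \cite{L1, Gh, L2}.

\smallskip
(b) It also contains Reimer's inequality \cite{R}. Let $E$ be the disjoint union of finite sets $E_1,\ldots,E_k$ carrying probability vectors $p_1,\ldots,p_k$, and let $K$ be the direct sum of the projections onto the vectors $\sqrt{p_j}$. Then $\m$ selects one point from each $E_j$ independently, and is thus the product measure on $\Omega=\prod_jE_j$. For an \emph{arbitrary} set $A\sub\Omega$, let $A^\uparrow$ consist of the subsets of $E$ that contain a partial selection all of whose completions lie in $A$. This event is increasing and coincides with $A$ on $\Omega$. Moreover, $A^\uparrow\circ B^\uparrow$ coincides on $\Omega$ with Reimer's event $A\,\square\,B$. Neither Reimer's inequality nor negative association is used in our proof.

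\smallskip
(c) The reduced Palm measures of $\m$ \cite{ST} and its conditional distributions in relatively compact regions \cite{GY, BQS} are again DPP's with Hermitian kernels. The theorem therefore applies to them as well.

\smallskip
(d) The Hermitian symmetry cannot be dropped. The kernel $\frac12\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)$ defines a process on two sites which are both occupied or both empty, with equal probabilities. Nor is there an extension to non-monotone events in the sense of Reimer: in the discrete case, the events $\{x\in\x\}$ and $\{y\notin\x\}$ have covariance $|K(x,y)|^2$ when $x\ne y$.
\end{rem}

Our first corollary settles the conjecture of \cite{BLPS}. Here $E$ is the edge set of a graph.

\begin{cor}\label{cor:trees}
The uniform spanning tree of a finite connected graph satisfies \eqref{eq:BK} for all increasing events. The same holds for the free and wired uniform spanning forests of a connected locally finite graph, for their versions with positive edge weights, and for the complements of all these random edge sets.
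\end{cor}

The theorem also has a functional form; for product measures see \cite{GR}. Given increasing $\cF$-measurable functions $f_1,\ldots,f_m:\cX\to[0,\infty[$, we define
\[
(f_1\odot\cdots\odot f_m)(\x)=\sup\, f_1(\a_1)\cdots f_m(\a_m)\,,
\]
where the supremum extends over all partitions of $\x$ into possibly empty sets $\a_1,\ldots,\a_m$. The set on which this function exceeds a given level is analytic, so that its integral is well-defined.

\begin{cor}\label{cor:functional}
For all such functions,
\begin{equation}\label{eq:functional}
\int f_1\odot\cdots\odot f_m\;d\m\le\prod_{j=1}^m\int f_j\,d\m\,.
\end{equation}
In particular, let $A_1,\ldots,A_m\in\cF$ be increasing, and let $Z(\x)$ be the largest number of these events that occur disjointly in $\x$. Then, for $s\ge1$,
\begin{equation}\label{eq:Poisson}
\int s^Z\,d\m\le\prod_{j=1}^m\big(1+(s-1)\m(A_j)\big)\le\exp\Big((s-1)\sum_{j=1}^m\m(A_j)\Big)\,.
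\end{equation}
\end{cor}

In \eqref{eq:functional} we use the convention $0\cdot\infty=0$. By \eqref{eq:Poisson}, the upper tail of $Z$ obeys the Chernoff bound of a Poisson variable with mean $\sum_j\m(A_j)$, however strongly the events overlap.

We turn to the Boolean model, in which a closed ball of radius $R>0$ is placed at each particle of a DPP on $\R^d$. Criteria for the absence and presence of percolation were given in \cite{GY, BY, GKP}. The BK inequality yields information on the whole regime of finite mean cluster size. Call two particles adjacent if their distance is at most $2R$, and consider the cubes $Q_j=2R\,(j+[0,1[^d)$, $j\in\Z^d$. We write $Q_j\leftrightarrow Q_k$ if a path of adjacent particles, possibly consisting of a single particle, starts in $Q_j$ and ends in $Q_k$. Let $C(\x)$ be the set of particles that can be reached by a path starting in $Q_0$. With $\|\cdot\|$ denoting the maximum norm, we set
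\[
\theta_n=\m\big(Q_0\leftrightarrow Q_j\text{ for some }\|j\|\ge n\big)\,,\qquad
\phi_L=\sum_{\|j\|=L}\m(Q_0\leftrightarrow Q_j)\,.
\]

\begin{cor}\label{cor:perc}
Let $E=\R^d$ and $\m$ be translation invariant. Then the following statements are equivalent:
\begin{enumerate}
\item $\int|C|\,d\m<\infty$;
\item $\phi_L<3^{-d}$ for some $L\ge1$;
\item $\theta_n$ decays exponentially as $n\to\infty$.
\end{enumerate}
\end{cor}

This is the analogue of Hammersley's theorem for independent percolation \cite[Section 6.1]{Gr}. It requires no rate of decay of the kernel. We do not show that (a) holds for all radii below the percolation threshold.

Finally we describe the structure behind Theorem~\ref{thm:BK}, using the notation of Subsection~\ref{subsec:theta}. To an increasing event $A$ on $[n]$ we associate the set
\[
Y_t(A)=\{z\in\C^r:\ \x_t(z)\in A\}\,,
\]
which is a periodic union of affine subspaces.

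\begin{thm}\label{thm:theta}
Let $M$ be admissible, $t$ regular, and $A,B$ increasing events on $[n]$.
\begin{enumerate}
\item The restriction map $W\to\C^{\cV_t}$ is an isomorphism, and
\[
\rk Y_t(A)=D\,\m_M(A)\,.
\]
\item For Lebesgue-almost all $w\in\C^r$,
\[
\rk\big(Y_t(A)\cap(Y_t(B)+w)\big)\ge D\,\m_M(A\circ B)\,.
\]
\item For arbitrary sets $Y,Y'\sub\C^r$,
\[
\frac1{D^2}\sum_{w\in\cR}\rk\big(Y\cap(Y'+w)\big)\le\frac{\rk Y\;\rk Y'}{D}\,.
\]
\end{enumerate}
\end{thm}

\begin{ex}
Let $M$ have the rows $(1,0)$, $(0,1)$ and $(1,1)$. Then $D=3$, and $\m_M$ is the uniform spanning tree of a triangle. The three edges correspond to three curves in the torus $\C^2/\G$, and any two of these curves meet in exactly one point. The three intersection points are the three spanning trees. By (a), each curve has rank $2$, since each edge belongs to two trees. For two different curves, (c) reads $1\le4/3$.
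\end{ex}

The construction depends on the matrix $M$ and not only on the stability of the generating polynomial. We do not know whether the BK inequality extends to all strongly Rayleigh measures.

\section{Proofs}\label{sec:proofs}

We first prove Theorem~\ref{thm:theta}, for which we fix an admissible matrix $M$. The first lemma says that a theta function is determined, on every intersection of our hyperplanes, by its values at vertices.

\begin{lem}\label{lem:interpolation}
Let $t$ be regular, $f\in W$ and $\a\sub[n]$. If $f(v)=0$ for all vertices $v$ with $\x_t(v)\supset\a$, then $f(z)=0$ for all $z\in\C^r$ with $\x_t(z)\supset\a$.
\end{lem}

\Proof We use downward induction on $|\a|$. For $|\a|\ge r$ there is nothing to prove, by (R1). So let $|\a|<r$, and let $z_0$ be such that $\x_t(z_0)\supset\a$. Put
\[
N=\bigcap_{j\in\a}\ker a_j\,,\qquad F=z_0+N\,,
\]
with $N=\C^r$ if $\a=\emptyset$. Then $\dim N=r-|\a|\ge1$, and $\x_t(z)\supset\a$ for all $z\in F$. Since $N$ is defined by equations with coefficients in $\GG$, it has a complex basis consisting of elements of $\G$. Hence $N/(N\cap\G)$ is compact, and $N\cap\G\ne\{0\}$.

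For $j\notin\a$ the form $a_j$ is not constant on $F$, because $M$ is admissible. The sets
\[
F_{j,\omega}=\{z\in F:\ a_j(z)=t_j+\omega\}\,,\qquad j\notin\a,\ \omega\in\GG\,,
\]
thus form a locally finite family of hyperplanes in $F$. They are pairwise distinct. Indeed, suppose that $F_{j,\omega}=F_{k,\omega'}$ with $j\ne k$. If $\dim N=1$, this set is a point whose configuration contains the $r+1$ elements of $\a\cup\{j,k\}$, contrary to (R1). If $\dim N\ge2$, the forms $a_j$ and $a_k$ are proportional on $N$. Then the at most $r$ rows with index in $\a\cup\{j,k\}$ are linearly dependent, contrary to admissibility.

Now consider the function
\[
\Theta(z)=\prod_{j\notin\a}\exp\big(\pi\,\ol{t_j}\,a_j(z)\big)\;\s\big(a_j(z)-t_j\big)\,,\qquad z\in F\,.
\]
It vanishes precisely on the hyperplanes $F_{j,\omega}$, and to first order on each of them. The induction hypothesis, applied to the sets $\a\cup\{j\}$, shows that $f$ vanishes on all these hyperplanes. By Lemma~\ref{lem:division}, $f=g\,\Theta$ on $F$ for a holomorphic function $g$ on $F$.

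Let $\g\in N\cap\G$ and $\omega_j=a_j(\g)\in\GG$. By \eqref{eq:sigma}, replacing $z$ by $z+\g$ multiplies the $j$th factor of $\Theta$ by
\[
\exp\big(\pi\,\ol{t_j}\,\omega_j-\pi\,\ol{\omega_j}\,t_j\big)\;\eps(\omega_j)\,
\exp\big(\pi\,\ol{\omega_j}\,a_j(z)+\tfrac\pi2|\omega_j|^2\big)\,.
\]
For $j\in\a$ this expression equals $1$, because then $\omega_j=0$. We may therefore take the product over all $j\in[n]$, and obtain $\Theta(z+\g)=\psi_t(\g)\,e_\g(z)\,\Theta(z)$. Consequently,
\begin{equation}\label{eq:g}
g(z+\g)=\psi_t(\g)^{-1}g(z)\qquad\text{for all }z\in F,\ \g\in N\cap\G\,.
\end{equation}
Since $|\psi_t(\g)|=1$ and $N/(N\cap\G)$ is compact, $g$ is bounded. By Liouville's theorem it is constant. Choosing $\g\ne0$ in \eqref{eq:g} and using (R2), we see that this constant is zero. Hence $f(z_0)=0$.\EndProof

For $\a=\emptyset$ the lemma states that the restriction map $W\to\C^{\cV_t}$ is injective. As regular parameters exist, we conclude that
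\begin{equation}\label{eq:dimbound}
1\le\dim W\le D\,.
\end{equation}
For $f,g\in W$ the function $f(z)\ol{g(z)}\,e^{-\pi h(z,z)}$ is $\G$-periodic, by \eqref{eq:factor}. Its integral over $\C^r/\G$ defines an inner product on $W$.

Translations act on entire functions by the formula
\[
(U_wf)(z)=\exp\big(\pi h(z,w)-\tfrac\pi2h(w,w)\big)\,f(z-w)\,,\qquad w\in\C^r .
\]
A direct computation gives
\begin{equation}\label{eq:Weyl}
U_wU_v=e^{-\pi i\,\im h(w,v)}\,U_{w+v}=e^{-2\pi i\,\im h(w,v)}\,U_vU_w
\end{equation}
and
\begin{equation}\label{eq:isometry}
|U_wf(z)|^2\,e^{-\pi h(z,z)}=|f(z-w)|^2\,e^{-\pi h(z-w,z-w)}\,.
\end{equation}
The next lemma is the classical irreducibility of the theta group, in the form we need.

\begin{lem}\label{lem:irreducible}
We have $\dim W=D$. For $w\in\G^*$, the operator $U_w$ maps $W$ unitarily onto itself, and every linear operator $T$ on $W$ satisfies
\begin{equation}\label{eq:average}
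\frac1{D^2}\sum_{w\in\cR}U_w\,T\,U_w^{-1}=\frac{\Tr T}{D}\,I\,.
\end{equation}
\end{lem}

\Proof If $w=(M^*M)^{-1}\g$ with $\g\in\G$, then $h(w,v)=\sum_k\ol{v_k}\,\g_k$. It follows that, for $v\in\C^r$,
\begin{equation}\label{eq:dual}
\im h(w,v)\in\Z\ \text{ for all }w\in\G^*\quad\Longleftrightarrow\quad v\in\G\,.
\end{equation}
By \eqref{eq:factor}, an entire function $f$ belongs to $W$ if and only if $U_{-\g}f=\chi(\g)f$ for all $\g\in\G$. If $w\in\G^*$, then $U_w$ commutes with all these $U_{-\g}$, by \eqref{eq:Weyl} and \eqref{eq:dual}. So it leaves $W$ invariant, and by \eqref{eq:isometry} it is unitary on $W$. From now on we regard these $U_w$ as operators on $W$.

For $v,w\in\G^*$, equation \eqref{eq:Weyl} reads
\begin{equation}\label{eq:conjugate}
U_wU_vU_w^{-1}=c_v(w)\,U_v\,,\qquad c_v(w)=e^{-2\pi i\,\im h(w,v)}\,.
\end{equation}
By \eqref{eq:dual} and the antisymmetry of $\im h$, the function $c_v$ is a character of the finite group $\G^*/\G$, and this character is non-trivial when $v\notin\G$. Taking traces in \eqref{eq:conjugate}, we find that $\Tr U_v=0$ for $v\in\G^*\sm\G$. Since $U_v^*U_{v'}$ is a multiple of $U_{v'-v}$, the $D^2$ operators $U_v$, $v\in\cR$, are pairwise orthogonal in the Hilbert--Schmidt sense. They are non-zero because $W\ne\{0\}$. In view of \eqref{eq:dimbound}, this is only possible if $\dim W=D$ and these operators form a basis of the space of all operators on $W$.

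It is thus enough to check \eqref{eq:average} for $T=U_v$ with $v\in\cR$. For $v=0$ both sides equal $I$. For $v\ne0$ both sides vanish, because a non-trivial character sums to zero.\EndProof

\Proof[ of Theorem \ref{thm:theta}] (a) The restriction map $W\to\C^{\cV_t}$ is injective, and both spaces have dimension $D$. So it is an isomorphism.

Suppose that $f\in W$ vanishes at all vertices in $Y_t(A)$, and let $z\in Y_t(A)$. Since $A$ is increasing, every vertex $v$ with $\x_t(v)\supset\x_t(z)$ belongs to $Y_t(A)$. Lemma~\ref{lem:interpolation} with $\a=\x_t(z)$ therefore gives $f(z)=0$. This shows that the restrictions to $Y_t(A)$ and to $\cV_t\cap Y_t(A)$ have the same kernel in $W$. Hence
\[
\rk Y_t(A)=\rk\big(\cV_t\cap Y_t(A)\big)=\big|\cV_t\cap Y_t(A)\big|=D\,\m_M(A)\,,
\]
where the last step is \eqref{eq:count}.

\smallskip
(b) Let $v_1,\ldots,v_m$ be those elements of $\cV_t$ whose configuration belongs to $A\circ B$. By \eqref{eq:count}, $m=D\,\m_M(A\circ B)$, and we may assume that $m\ge1$. By (a) there exist $f_1,\ldots,f_m\in W$ with $f_k(v_l)=\delta_{kl}$. For each $l$ we choose a partition
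\[
\x_t(v_l)=\a_l\cup\b_l\,,\qquad \a_l\in A,\quad \b_l\in B,\quad \a_l\cap\b_l=\emptyset\,.
\]
We now keep the hyperplanes through $v_l$ with label in $\a_l$ fixed, and translate those with label in $\b_l$ by $w$. That is, we let $v_l(w)$ be the solution $z$ of the linear system
\begin{equation}\label{eq:moved}
a_j(z)=a_j(v_l)\ \text{ for }j\in\a_l\,,\qquad
a_j(z-w)=a_j(v_l)\ \text{ for }j\in\b_l\,.
\end{equation}
Because $\a_l$ and $\b_l$ are disjoint, these are $r$ equations involving $r$ linearly independent forms. So $v_l(w)$ is well-defined, it is a complex affine function of $w$, and $v_l(0)=v_l$. By \eqref{eq:moved} we have $\x_t(v_l(w))\supset\a_l$ and $\x_t(v_l(w)-w)\supset\b_l$. As $A$ and $B$ are increasing, this implies that
\[
v_l(w)\in Y_t(A)\cap(Y_t(B)+w)\qquad\text{for all $l$ and $w$.}
\]
The function $w\mapsto\det\big(f_k(v_l(w))\big)_{k,l\le m}$ is entire and equals $1$ at $w=0$. It is therefore non-zero almost everywhere. Wherever it is non-zero, the restrictions of $f_1,\ldots,f_m$ to $Y_t(A)\cap(Y_t(B)+w)$ are linearly independent. This proves (b).

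\smallskip
(c) For $Y\sub\C^r$ let $W_Y$ be the orthogonal complement of $\{f\in W:f|_Y=0\}$ in $W$, and $P_Y$ the orthogonal projection onto $W_Y$. Then $\Tr P_Y=\dim W_Y=\rk Y$, and $W_Y$ increases with $Y$. For any two sets $Y$ and $Y''$, the positive operator $P_YP_{Y''}P_Y$ acts as the identity on $W_{Y\cap Y''}$. Hence
\[
\rk(Y\cap Y'')\le\Tr(P_YP_{Y''}P_Y)=\Tr(P_YP_{Y''})\,.
\]
Next, $f$ vanishes on $Y'$ if and only if $U_wf$ vanishes on $Y'+w$. For $w\in\G^*$, the unitarity of $U_w$ thus gives $P_{Y'+w}=U_wP_{Y'}U_w^{-1}$. Using \eqref{eq:average} we arrive at
\[
\frac1{D^2}\sum_{w\in\cR}\rk\big(Y\cap(Y'+w)\big)
\le\frac1{D^2}\sum_{w\in\cR}\Tr\big(P_Y\,U_wP_{Y'}U_w^{-1}\big)
=\frac{\Tr P_Y\;\Tr P_{Y'}}{D}\,,
\]
as required.\EndProof

The three parts of the theorem combine to give the BK inequality on finite sets.

\begin{prop}\label{prop:finite}
Let $K$ be a Hermitian $n\times n$ matrix with $0\le K\le I$. Then the DPP on $[n]$ with kernel $K$ satisfies \eqref{eq:BK} for all increasing events $A$ and $B$.
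\end{prop}

\Proof Consider first the measure $\m_M$ for an admissible matrix $M$, and fix a regular $t$. By Remark~\ref{rem:regular}(b), Theorem~\ref{thm:theta}(b) and the finiteness of $\cR$, there exists some $w_0\in\C^r$ such that $t'=t+Mw_0$ is regular and
\[
D\,\m_M(A\circ B)\le\rk\big(Y_t(A)\cap(Y_t(B)+w_0+w)\big)\qquad\text{for all }w\in\cR\,.
\]
Note that $Y_t(B)+w_0=Y_{t'}(B)$. Averaging over $w\in\cR$ and applying parts (c) and (a) of Theorem~\ref{thm:theta}, we get
\[
D\,\m_M(A\circ B)\le\frac{\rk Y_t(A)\;\rk Y_{t'}(B)}{D}=D\,\m_M(A)\,\m_M(B)\,.
\]
So \eqref{eq:BK} holds for $\m_M$.

By \eqref{eq:muM}, $\m_M$ depends continuously on $M$ within the matrices of rank $r$, and it does not change when $M$ is multiplied by a non-zero scalar. The matrices with entries in $\Q+i\Q$ and non-vanishing $r\times r$ minors are dense, and each of them has an admissible multiple. Hence \eqref{eq:BK} holds for $\m_M$ whenever $M$ has rank $r$.

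Finally, given $K$, consider the $2n\times n$ matrix
\[
M=\begin{pmatrix}\sqrt K\\ \sqrt{I-K}\end{pmatrix}.
\]
Then $M^*M=I$, and the upper left block of the projection $MM^*$ is $K$. Under $\m_M$, the set $\x\cap[n]$ is therefore the DPP with kernel $K$. Taking preimages under the map $\x\mapsto\x\cap[n]$ preserves increasing events and commutes with the operation $\circ$. The proposition follows.\EndProof

The passage to general state spaces has two steps. The first one concerns finitely many counting variables and uses Goldman's idea of transference \cite{Go1}; see also \cite{L2}. We equip $\N_0^k$ with the coordinatewise order.

\begin{lem}\label{lem:counts}
Assume {\rm(H)}, let $\L_1,\ldots,\L_k\in\cB_0$ be disjoint, and set $\bN=(N_{\L_1},\ldots,N_{\L_k})$. Then, for any increasing sets $S,T\sub\N_0^k$,
\begin{equation}\label{eq:counts}
\m(\bN\in S+T)\le\m(\bN\in S)\,\m(\bN\in T)\,.
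\end{equation}
\end{lem}

\Proof Let $\L=\bigcup_j\L_j$. We may assume that $\lambda(\L)>0$, since otherwise $\bN=0$ almost surely. Choose an orthonormal basis $u_1,u_2,\ldots$ of $L^2(\L,\lambda)$ in which each $u_l$ belongs to one of the subspaces $L^2(\L_j,\lambda)$, and call this $j$ the colour of $l$. Let $P_n$ be the projection onto the span of $u_1,\ldots,u_n$. The matrix of $P_nK_\L P_n$ in this basis defines a DPP $\m_n$ on $[n]$. Let $\bN_n$ be the vector counting its particles of each colour. Since
\[
\{\bN_n\in S+T\}=\{\bN_n\in S\}\circ\{\bN_n\in T\}\,,
\]
Proposition~\ref{prop:finite} shows that \eqref{eq:counts} holds for $\bN_n$ under $\m_n$.

For $s\in[0,1]^k$ put $g=\sum_j(s_j-1)1_{\L_j}$. Multiplication by $g$ is diagonal in the chosen basis. By \eqref{eq:DPP}, the generating functions of $\bN_n$ and $\bN$ at $s$ are thus $\det(I+gP_nK_\L P_n)$ and $\det(I+gK_\L)$, respectively. If the basis is finite, they coincide for the largest $n$. Otherwise $P_nK_\L P_n\to K_\L$ in trace norm, and the Fredholm determinant is continuous in this norm \cite{Si}. So $\bN_n$ converges to $\bN$ in distribution, and hence in total variation because $\N_0^k$ is discrete. This gives \eqref{eq:counts}.\EndProof

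The second step is an approximation of increasing events by events that depend on finitely many counting variables.

\medskip
\Proof[ of Theorem \ref{thm:BK}] By induction it suffices to consider two increasing events $A$ and $B$. Let $\delta>0$. Lemma~\ref{lem:compact} provides compact sets $A'\sub A$ and $B'\sub B$ such that
\begin{equation}\label{eq:inner}
\m(A\circ B)\le\m(A'+B')+\delta\,,
\end{equation}
where the sum is taken in $\cM$.

Choose open sets $\D_n\in\cB_0$ increasing to $E$, and finite Borel partitions $\cP_n$ of $\D_n$ into cells of diameter at most $1/n$, in such a way that each cell of $\cP_n$ is a union of cells of $\cP_{n+1}$. Write $\bN^{(n)}=(N_\L)_{\L\in\cP_n}$. Let $S_n$ be the set of integer vectors that dominate $\bN^{(n)}(\a)$ for some $\a\in A'$, and put $A^{(n)}=\{\bN^{(n)}\in S_n\}$. Define $T_n$ and $B^{(n)}$ in the same way from $B'$. Every configuration $\x\in A'+B'$ satisfies $\bN^{(n)}(\x)\in S_n+T_n$. By \eqref{eq:inner} and Lemma~\ref{lem:counts},
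\begin{equation}\label{eq:approx}
\m(A\circ B)\le\m(A^{(n)})\,\m(B^{(n)})+\delta\,.
\end{equation}

The events $A^{(n)}$ decrease with $n$, and we claim that their intersection is contained in $A$. Let $\x$ belong to this intersection, and choose $\a_n\in A'$ with $\bN^{(n)}(\a_n)\le\bN^{(n)}(\x)$. Along a subsequence, $\a_n$ converges vaguely to some $\a\in A'$. Let $\ph\ge0$ be continuous with compact support, and $k$ so large that this support lies in $\D_k$. For $n\ge k$ we can map $\a_n\cap\D_k$ injectively into $\x\cap\D_k$ so that each point stays in its cell of $\cP_n$. Therefore
\[
\sum_{x\in\a_n}\ph(x)\le\sum_{x\in\x}\ph(x)+N_{\D_k}(\x)\,
\sup\big\{|\ph(x)-\ph(y)|:\ x,y\in\D_k,\ {\rm dist}(x,y)\le1/n\big\}\,.
\]
The supremum tends to zero, whence $\sum_{x\in\a}\ph(x)\le\sum_{x\in\x}\ph(x)$. As $\ph$ was arbitrary, $\a\sub\x$. Since $\a\in A$ and $A$ is increasing, $\x\in A$. This proves the claim.

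It follows that $\lim_n\m(A^{(n)})\le\m(A)$, and likewise $\lim_n\m(B^{(n)})\le\m(B)$. Letting $n\to\infty$ and then $\delta\to0$ in \eqref{eq:approx} completes the proof.\EndProof

It remains to derive the corollaries.

\medskip
\Proof[ of Corollary \ref{cor:trees}] By the transfer current theorem \cite{BP, BLPS}, each of the tree and forest measures is a DPP on the edge set whose kernel is an orthogonal projection. In the discrete case, the complement of a DPP with kernel $K$ is a DPP with kernel $I-K$ \cite{L1}. Theorem~\ref{thm:BK} thus applies in all cases.\EndProof

\Proof[ of Corollary \ref{cor:functional}] By truncation, monotone convergence and scaling we may assume that $0\le f_j\le1$. Let $E'$ be the disjoint union of $E$ and of $m$ copies $I_1,\ldots,I_m$ of $[0,1]$, each with Lebesgue measure. Consider the direct sum of $K$ and of the projections onto the constants in the spaces $L^2(I_j)$. By \eqref{eq:DPP}, the associated DPP $\m'$ consists of a configuration $\x$ with law $\m$ and of uniformly distributed points $x_j\in I_j$, all independent. The events
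\[
A_j'=\{\zeta:\ x<f_j(\zeta\cap E)\text{ for some }x\in\zeta\cap I_j\}
\]
are increasing, and $\m'(A_j')=\int f_j\,d\m$. For any partition $\a_1,\ldots,\a_m$ of $\x$, the event $A_1'\circ\cdots\circ A_m'$ occurs as soon as $x_j<f_j(\a_j)$ for all $j$. Its conditional probability given $\x$ is therefore at least $(f_1\odot\cdots\odot f_m)(\x)$. Fubini's theorem and Theorem~\ref{thm:BK} for $\m'$ now give \eqref{eq:functional}.

To obtain \eqref{eq:Poisson} we take $f_j=1+(s-1)1_{A_j}$, for which $f_1\odot\cdots\odot f_m=s^Z$.\EndProof

\Proof[ of Corollary \ref{cor:perc}] Since $\sum_L\phi_L\le\int|C|\,d\m$, (a) implies (b).

Assume (b), and let $n>L$. Consider a self-avoiding path $x_0,\ldots,x_m$ of particles from $Q_0$ to a cube $Q_l$ with $\|l\|\ge n$. The indices of the cubes containing two adjacent particles differ by at most $1$ in the maximum norm. So there is a first particle $x_k$ lying in a cube $Q_j$ with $\|j\|=L$. We have $k<m$, and $x_{k+1}$ lies in a cube $Q_{j'}$ with $\|j'-j\|\le1$. The disjoint sets $\{x_0,\ldots,x_k\}$ and $\{x_{k+1},\ldots,x_m\}$ show that the event
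\[
\{Q_0\leftrightarrow Q_j\}\circ\{Q_{j'}\leftrightarrow Q_{l'}\text{ for some }\|l'-j'\|\ge n-L-1\}
\]
occurs. Summing over $j$ and $j'$, and using Theorem~\ref{thm:BK} and translation invariance, we find $\theta_n\le3^d\phi_L\,\theta_{n-L-1}$. Hence $\theta_n\le(3^d\phi_L)^{\lfloor n/(L+1)\rfloor}$, which proves (c).

Finally, $N_{Q_0}$ has a finite second moment by \eqref{eq:DPP}. The Cauchy--Schwarz inequality gives
\[
\int|C|\,d\m\le\sum_{j\in\Z^d}\int N_{Q_j}1_{\{Q_0\leftrightarrow Q_j\}}\,d\m
\le\Big(\int N_{Q_0}^2\,d\m\Big)^{1/2}\sum_{j\in\Z^d}\theta_{\|j\|}^{1/2}\,,
\]
so that (c) implies (a).\EndProof

\renewcommand{\thesection}{\Alph{section}}
\setcounter{section}{0}
\section{Appendix}

The following three lemmas adapt standard facts to our setting. The first one identifies the constants in the transformation law of the Weierstrass function.

\begin{lem}\label{lem:sigma}
The Weierstrass function $\s$ of the lattice $\GG$ satisfies \eqref{eq:sigma}.
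\end{lem}

\Proof For any lattice, $\s$ is entire with simple zeros exactly at the lattice points, and
\[
\s(u+\omega)=\eps(\omega)\exp\big(\eta(\omega)(u+\omega/2)\big)\,\s(u)\,,
\]
where $\eta(\omega)=\zeta(u+\omega)-\zeta(u)$ is the additive quasi-period map of $\zeta=\s'/\s$; see \cite[Section I.5]{Sil}. Since $i\GG=\GG$, we have $\zeta(iu)=-i\zeta(u)$ and thus $\eta(i)=-i\eta(1)$. Legendre's relation $i\eta(1)-\eta(i)=2\pi i$ then gives $\eta(1)=\pi$. Hence $\eta(\omega)=\pi\ol\omega$.\EndProof

The second lemma justifies the division in the proof of Lemma~\ref{lem:interpolation}.

\begin{lem}\label{lem:division}
Let $f$ and $\Theta$ be holomorphic on a complex affine space $F$ of positive dimension. Suppose that, near each point, $\Theta$ is the product of a zero-free holomorphic function and finitely many non-constant affine functions with pairwise distinct zero sets. If $f$ vanishes on $\{\Theta=0\}$, then $f/\Theta$ extends holomorphically to $F$.
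\end{lem}

\Proof The statement is local. On a small ball around a given point we can write $\Theta=u\,\ell_1\cdots\ell_k$, where $u$ has no zeros and the affine functions $\ell_j$ vanish at the centre. We may assume that $k\ge1$. A Taylor expansion in coordinates of which $\ell_1$ is the first shows that $f/\ell_1$ is holomorphic. For $j\ge2$, this quotient vanishes on $\{\ell_j=0\}\sm\{\ell_1=0\}$, and by continuity on $\{\ell_j=0\}$. We can therefore divide by $\ell_2,\ldots,\ell_k$ in turn.\EndProof

The last lemma reduces disjoint occurrence to compact families of configurations. A point process is regarded here as a measure on $\cM$.

\begin{lem}\label{lem:compact}
Let $\m$ be any probability measure on $(\cX,\cF)$, let $A$ and $B$ be increasing events, and $\delta>0$. Then there exist compact sets $A'\sub A$ and $B'\sub B$ with $\m(A'+B')\ge\m(A\circ B)-\delta$.
\end{lem}

\Proof Let $G$ be the analytic set \eqref{eq:G}. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, the addition map from $G$ onto $A\circ B$ has a universally measurable right inverse $\rho$. Let $\nu$ be the image under $\rho$ of the restriction of $\m$ to $A\circ B$. This is a finite Borel measure on the Polish space $\cM^2$, and $\nu(G)=\m(A\circ B)$. By inner regularity there exists a compact set $G'\sub G$ with $\nu(G')\ge\m(A\circ B)-\delta$. Let $A'$ and $B'$ be its two coordinate projections. Then $A'+B'$ is compact and contains $\rho^{-1}(G')$, so that $\m(A'+B')\ge\nu(G')$.\EndProof

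\begin{thebibliography}{99}
\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, and O. Schramm, Uniform spanning forests, {\it Ann. Probab.} {\bf 29}, 1--65 (2001).
\bibitem{BG} J. van den Berg and A. Gandolfi, BK-type inequalities and generalized random-cluster representations, {\it Probab. Theory Relat. Fields} {\bf 157}, 157--181 (2013).
\bibitem{BJ} J. van den Berg and J. Jonasson, A BK inequality for randomly drawn subsets of fixed size, {\it Probab. Theory Relat. Fields} {\bf 154}, 835--844 (2012).
\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, {\it J. Appl. Probab.} {\bf 22}, 556--569 (1985).
\bibitem{BL} C. Birkenhake and H. Lange, {\it Complex abelian varieties}, 2nd ed., Springer, Berlin, 2004.
\bibitem{BY} B. B{\l}aszczyszyn and D. Yogeshwaran, Clustering and percolation of point processes, {\it Electron. J. Probab.} {\bf 18}, no. 72, 1--20 (2013).
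\bibitem{BBL} J. Borcea, P. Br\"and\'en, and T. M. Liggett, Negative dependence and the geometry of polynomials, {\it J. Amer. Math. Soc.} {\bf 22}, 521--567 (2009).
\bibitem{BQS} A. I. Bufetov, Y. Qiu, and A. Shamov, Kernels of conditional determinantal measures and the Lyons--Peres completeness conjecture, {\it J. Eur. Math. Soc.} {\bf 23}, 1477--1519 (2021).
\bibitem{BP} R. Burton and R. Pemantle, Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances, {\it Ann. Probab.} {\bf 21}, 1329--1371 (1993).
\bibitem{CY} K. C. Chung and T. H. Yao, On lattices admitting unique Lagrange interpolations, {\it SIAM J. Numer. Anal.} {\bf 14}, 735--743 (1977).
\bibitem{FM} T. Feder and M. Mihail, Balanced matroids. In: {\it Proceedings of the 24th Annual ACM Symposium on Theory of Computing}, 26--38 (1992).
\bibitem{GY} H.-O. Georgii and H. J. Yoo, Conditional intensity and Gibbsianness of determinantal point processes, {\it J. Stat. Phys.} {\bf 118}, 55--84 (2005).
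\bibitem{Gh} S. Ghosh, Determinantal processes and completeness of random exponentials: the critical case, {\it Probab. Theory Relat. Fields} {\bf 163}, 643--665 (2015).
\bibitem{GKP} S. Ghosh, M. Krishnapur, and Y. Peres, Continuum percolation for Gaussian zeroes and Ginibre eigenvalues, {\it Ann. Probab.} {\bf 44}, 3357--3384 (2016).
\bibitem{Go1} A. Goldman, The Palm measure and the Voronoi tessellation for the Ginibre process, {\it Ann. Appl. Probab.} {\bf 20}, 90--128 (2010).
\bibitem{Go2} A. Goldman, A note related to the CS decomposition and the BK inequality for discrete determinantal processes, arXiv:1905.03579.
\bibitem{GR} L. Goldstein and Y. Rinott, Functional BKR inequalities, and their duals, with applications, {\it J. Theoret. Probab.} {\bf 20}, 275--293 (2007).
\bibitem{Gr} G. Grimmett, {\it Percolation}, 2nd ed., Springer, Berlin, 1999.
\bibitem{Ke} A. S. Kechris, {\it Classical descriptive set theory}, Springer, New York, 1995.
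\bibitem{LV} A. Levin and A. Varchenko, Cohomology of the complement to an elliptic arrangement, arXiv:1106.5735.
\bibitem{L1} R. Lyons, Determinantal probability measures, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 98}, 167--212 (2003).
\bibitem{L2} R. Lyons, Determinantal probability: basic properties and conjectures. In: {\it Proceedings of the International Congress of Mathematicians, Seoul 2014}, Vol. IV, 137--161; arXiv:1406.2707.
\bibitem{Ma} O. Macchi, The coincidence approach to stochastic point processes, {\it Adv. Appl. Probab.} {\bf 7}, 83--122 (1975).
\bibitem{Mk} K. Markstr\"om, Closure properties and negatively associated measures violating the van den Berg--Kesten inequality, {\it Electron. Commun. Probab.} {\bf 15}, 449--456 (2010).
\bibitem{MR} R. Meester and R. Roy, {\it Continuum percolation}, Cambridge University Press, 1996.
\bibitem{R} D. Reimer, Proof of the van den Berg--Kesten conjecture, {\it Combin. Probab. Comput.} {\bf 9}, 27--32 (2000).
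\bibitem{ST} T. Shirai and Y. Takahashi, Random point fields associated with certain Fredholm determinants I: fermion, Poisson and boson point processes, {\it J. Funct. Anal.} {\bf 205}, 414--463 (2003).
\bibitem{Sil} J. H. Silverman, {\it Advanced topics in the arithmetic of elliptic curves}, Springer, New York, 1994.
\bibitem{Si} B. Simon, {\it Trace ideals and their applications}, Cambridge University Press, 1979.
\bibitem{So} A. Soshnikov, Determinantal random point fields, {\it Russ. Math. Surv.} {\bf 55}, 923--975 (2000).
\end{thebibliography}
\end{document}
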